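# The singular set in the obstacle problem lies in a C² manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, the entire singular set of the classical obstacle problem is locally contained in a single $C^2$ manifold. The best previous regularity, for $n\ge3$, was $C^{1,\log}$. We also determine the exact order of convergence to the blow-up at every anomalous point. This gives the optimal modulus in Caffarelli's second-order expansion.

## 1. Introduction

Let $n\ge3$, and let $u$ solve
$$\Delta u=\chi_{\{u>0\}},\qquad u\ge0$$
in an open subset of $\mathbb R^n$. Write $\Lambda=\{u=0\}$. A free boundary point $x_0$ is *singular* if
$$\varepsilon_{x_0}(r):=r^{-2}\sup_{|x|\le r}|u(x_0+x)-p_{x_0}(x)|\to0\qquad(r\to0),$$
where $p_{x_0}(x)=\frac12x\cdot A_{x_0}x$, $A_{x_0}\ge0$ and $\operatorname{tr}A_{x_0}=1$. The singular set $\Sigma$ splits into strata $\Sigma_m=\{\dim\ker A_{x_0}=m\}$. Points of $\Sigma_0$ are isolated. A singular point is *anomalous* if $\varepsilon_{x_0}(r)\ne O(r)$.

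### Previous results

- Caffarelli [C] proved that $\Sigma_m$ is locally contained in an $m$-dimensional $C^1$ manifold.
- Colombo, Spolaor and Velichkov [CSV] improved this to $C^{1,\log}$. They obtained the convergence rate $|\log r|^{-2/(n-1)}$ in $L^1(\partial B_1)$.
- Figalli and Serra [FS] obtained a $C^2$ curve when $n=2$. For $n\ge3$, after discarding lower-dimensional subsets, they covered each stratum locally by a $C^{1,1}$ manifold, or by countably many $C^2$ manifolds. They also constructed anomalous points in $\Sigma_m$ for $1\le m\le n-2$.
- Franceschini and Savin [FSa] excluded anomalous points from $\Sigma_{n-1}$. That stratum therefore lies locally in a $C^{1,1}$ hypersurface.
- Franceschini and Zatoń [FZ] obtained a $C^\infty$ hypersurface after discarding a set of dimension at most $n-2$.

For the whole singular set, and for each whole lower stratum, the best result remained $C^{1,\log}$. The true rate of convergence at anomalous points was also unknown.

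### New results

Define
$$\omega_2(r)=\sqrt{|\log r|}\;e^{-2\sqrt{|\log r|}},\qquad \omega_k(r)=|\log r|^{-2/(k-2)}\quad(k\ge3).$$

**Theorem 1.** *Let $x_*\in\Sigma_m$ with $1\le m\le n-1$. Near $x_*$, the entire set $\Sigma$ is contained in an $m$-dimensional manifold of class $C^2$, and in fact of class $C^{2,\omega_{n-1}}$.*

*If only $\Sigma_m$ is to be covered, the manifold can be taken of class $C^{2,\omega_{n-m}}$ when $m\le n-2$, and of class $C^{2,\alpha}$ for any given $\alpha<1$ when $m=n-1$.*

**Theorem 2.** *Let $u$ be a solution in $B_2$, and let $0$ be a singular point with $\operatorname{rank}A_0=k$, where $2\le k\le n-1$. Then*
$$\varepsilon_0(r)\le C(n)\,\omega_k(r)\qquad(0<r\le\tfrac12).$$
*If $0$ is anomalous, then also $\liminf_{r\to0}\varepsilon_0(r)/\omega_k(r)>0$.*

Anomalous points of each such rank exist, so all these rates are attained. The optimal modulus valid at all singular points is therefore $\omega_2$ for $n=3$, and $|\log r|^{-2/(n-3)}$ for $n\ge4$. We do not claim that the regularity in Theorem 1 is optimal.

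### Method and credit

The starting idea comes from Kim, Jeon and Oh [KJO, §§4–5], who study the perpetual Heston put. They treat a thin contact set as the source of a potential and subtract the Taylor terms of that potential. The sign of the first borderline term forces a Dini condition on the contact set. Evaluating the potential on the axis then gives a differential relation in $\log(1/r)$, which selects the rate. Sections 3, 6 and 7 carry this out at singular points of the obstacle problem.

Theorem 1 needs a further idea, because $u$ has no $C^{2,\alpha}$ expansion at an anomalous point. We use the Dini condition to show that the *odd part* of $u$, under a suitable reflection, always has a third-order expansion. The odd part alone locates the nearby singular points.

Several ingredients have precedents.

- Newtonian potentials with Taylor terms subtracted appear in [KM], and quadratic terms are tracked across scales in [ALS].
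- At cubic points of the top stratum in $\mathbb R^5$, S. Kim [K] estimates the odd part using reflected kernels.
- Ellipsoidal cross-sections near singular points are studied in [ESW].
- For mean curvature flow, [SWX] factors out slowly decaying modes that do not affect the curvature of the singular set.

## 2. Tools

We write $\|f\|_r$ for the mean of $|f|$ over $B_r$, and $|P|$ for a norm of the coefficients of a polynomial $P$. We set $u_r(x)=r^{-2}u(rx)$ and $\Lambda_r=r^{-1}\Lambda$. The threshold in "for small $r$" has the same dependence as the constants.

A nondecreasing function $\omega:(0,1]\to(0,\infty)$ is *admissible* if $\omega(0+)=0$ and $r^{-\alpha}\omega(r)$ is nonincreasing for some $\alpha<1$. Every modulus of continuity has an admissible majorant. Each $\omega_k$ agrees near $0$ with an admissible function.

We use four known results. In (A)–(C), $u$ is a solution in $B_2$ and $0\in\Sigma$.

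**(A)** [C] We have $u\in C^{1,1}_{\rm loc}$, and $\varepsilon_0\le\omega_*$ on $(0,1]$ for an admissible $\omega_*$ depending only on $n$.

**(B)** [M; FS, Cor. 2.7] If $p'\ge0$ is a homogeneous quadratic with $\Delta p'=1$, then $\int_{\partial B_1}(u_r-p')^2$ is nondecreasing in $r$.

**(C)** [FS, Lemma 2.6, Cor. 2.9, Prop. 2.10; FSa, Thm. 2] Either $\varepsilon_0(r)\le C(n)r$ on $(0,1]$, or $r^{-\gamma}\varepsilon_0(r)\to\infty$ for every $\gamma>0$. The first alternative holds on $\Sigma_0\cup\Sigma_{n-1}$.

**(D)** (Whitney–Glaeser [G].) Let $\omega$ be admissible and let $Z\subset\mathbb R^m$ have diameter at most $1$. Let $J_a$, $a\in Z$, be a bounded family of polynomials of degree at most two, with
$$|J_a-J_b|\le C|a-b|^2\omega(|a-b|)\quad\text{on }B_{|a-b|}(b).$$
Then some $C^{2,\omega}$ function has Taylor polynomial $J_a$ at each $a\in Z$.

We also use the following observation. If $u_1,u_2$ are solutions and $v=u_1-u_2$, then $v$ and $\Delta v$ have the same sign wherever $\Delta v\neq0$. Kato's inequality gives
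$$v\Delta v\ge0,\qquad \Delta|v|\ge|\Delta v|=\chi_{\{u_1=0\}\triangle\{u_2=0\}}.\tag{2.1}$$
In particular, $|v|$ is subharmonic and $v$ satisfies the Caccioppoli inequality.

## 3. The contact set as a source

Let $u$ be a solution in $B_2$ with $0\in\Sigma$. We drop the subscript $0$ from $p$, $A$ and $\varepsilon$. Define
$$D(r)=\frac{|\Lambda\cap B_r|}{r^n},\qquad E(r)=\int_{\Lambda\cap B_r}\frac{d\xi}{|\xi|^n}=D(r)+n\int_0^rD(s)\frac{ds}s,$$
$$\bar D(r)=r+\int_0^1D(s)\min\Big\{\frac sr,\frac rs\Big\}\frac{ds}s .$$
For small $r$ we have $D(8r)\le C\bar D(r)$.

Let $\Gamma(x)=|x|^{2-n}/((n-2)|\mathbb S^{n-1}|)$. Let $\Gamma_j(x,\xi)$ be the term of degree $j$ in the Taylor expansion of $\Gamma(x-\xi)$ at $x=0$. In particular,
$$\Gamma_2(x,\xi)=\frac{n(x\cdot\xi)^2-|x|^2|\xi|^2}{2|\mathbb S^{n-1}|\,|\xi|^{n+2}} .$$

**Proposition 3.** *The integral $E(r)$ is finite. Put*
$$Q_r=-\int_{\Lambda\cap B_r}\Gamma_2(\cdot,\xi)\,d\xi,\qquad\Psi_r=\Gamma*\chi_{\Lambda_r\cap B_8}.$$
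*For small $r$, with dimensional constants, $|Q_r|\asymp E(r)$ and*
$$u_r=p+Q_r+\Psi_r+O(\bar D(r))\quad\text{in }B_4.\tag{3.1}$$
*If $\varepsilon\le\omega$ with $\omega$ admissible, then $E+\bar D\le C(n,\omega)\,\omega$.*

*Proof.* Let $w=u-p$, so that $\Delta w=-\chi_\Lambda$. Take an admissible $\omega\ge\varepsilon$, for example $\omega_*$. Testing the equation with a cutoff gives $D\le C\omega$. Hence $\bar D\le C\omega$.

The function $w-\Gamma*\chi_{\Lambda\cap B_{1/2}}$ is harmonic and bounded by $C(n)$ in $B_{1/2}$. The kernels $\Gamma_0$ and $\Gamma_1$ are integrable in $\xi$. So there is a polynomial $P$ of degree at most two such that, near $0$,
$$w(x)=P(x)+\int_{\Lambda\cap B_{1/2}}\big(\Gamma(x-\xi)-\Gamma_0-\Gamma_1\big)\,d\xi+O(|x|^3).$$

Let $|x|\le4r$. For $|\xi|<8r$ we use $|\Gamma_j|\le Cr^j|\xi|^{2-n-j}$. For $|\xi|\ge8r$ the integrand is $\Gamma_2+O(r^3|\xi|^{-n-1})$. Summing over dyadic shells gives
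$$w=P_r+\Gamma*\chi_{\Lambda\cap B_{8r}}+O(r^2\bar D(r)),\qquad P_r:=P+\int_{\Lambda\cap(B_{1/2}\setminus B_r)}\Gamma_2\,d\xi .$$
The convolution has mean at most $Cr^2D(8r)$ on $B_r$. Therefore $\|P_r\|_r\le Cr^2\omega(r)$. It follows that $P$ has no affine part and that $|P_r|\le C\omega(r)$.

Choose the $x_1$-axis along an eigenvector of $A$ with eigenvalue at least $1/n$. For $\xi\in\Lambda$ we have $\xi_1^2/(2n)\le p(\xi)\le\omega_*(|\xi|)|\xi|^2$. Thus, for small $\xi\in\Lambda$,
$$-\partial_{x_1}^2\Gamma_2(x,\xi)\ge c|\xi|^{-n}.$$
Since $P_r\to0$, monotone convergence shows that $E$ is finite. Then $P_r=Q_r$ and $|Q_r|\asymp E(r)$. Rescaling gives (3.1). ∎

Now set $F(r)=\int_0^r\bar D(s)\,ds/s$. By Fubini's theorem,
$$F(r)=r+\int_0^rD(s)\Big(2-\frac sr\Big)\frac{ds}s+\int_r^1D(s)\,\frac rs\,\frac{ds}s .$$
Also $\|\Psi_r\|_4\le C\bar D$, and $|u_r-p|$ is subharmonic. With (3.1), these facts give, for small $r$,
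$$F\asymp E+\bar D,\qquad rF'=\bar D\le F,\qquad c\,\varepsilon\le F\le C(\varepsilon+\bar D).\tag{3.2}$$
In particular, $F(4r)\le4F(r)$ and $F\le C\omega_*$.

## 4. Reflection symmetry to third order

Write $x=(y,z)\in\mathbb R^{n-m}\times\mathbb R^m$. Suppose that $A=A'\oplus A''$ in these coordinates, with $A'\ge\mu I$ for some $\mu>0$. We allow $A''\neq0$. Constants in this section may depend on $n$ and $\mu$. Put
$$\sigma(y,z)=(-y,z),\qquad v=u-u\circ\sigma,\qquad S(r)=\sup_{B_r}|v|,$$
$$\beta(r)=\min\{\|v-h\|_r:\ h\text{ harmonic in }B_r\}.$$
The minimum is attained, by compactness of harmonic functions. The words "odd" and "even" refer to $\sigma$.

**Lemma 4.** *For small $r$,*
$$\beta(r)\le4^{-5}\beta(4r)+C\,D(4r)\,S(4r).$$

*Proof.* Replace $u$ by $u_r$, and write $D,S,\beta$ for their values at radius $4$. Let $h$ attain the minimum defining $\beta$, and set $\Phi=v-h$. Since $\beta\le S$, we have $\|h\|_{C^2(B_{7/2})}\le CS$.

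*Step 1: an energy bound.* From $v\Delta v\ge0$ we get
$$|\nabla\Phi|^2\le\tfrac12\Delta(\Phi^2)+h\,\Delta\Phi .$$
Test this with a cutoff $\chi\in C_c^\infty(B_{7/2})$ equal to one on $B_3$:
$$\int_{B_3}|\nabla\Phi|^2\le\int\Phi\,\big(\tfrac12\Phi\,\Delta\chi+\Delta(\chi h)\big)\le CS\beta.\tag{4.1}$$

*Step 2: the even part.* Let
$$\bar u=\tfrac12(u+u\circ\sigma),\qquad\Psi=\tfrac12\,\Gamma*\big((\chi_\Lambda+\chi_{\sigma\Lambda})\chi_{B_4}\big).$$
The Plancherel and Sobolev inequalities give
$$\|\nabla^2\Psi\|_{L^2}+\|\nabla\Psi\|_{L^{2n/(n-2)}}\le CD^{1/2}.\tag{4.2}$$
The function $H=\bar u-p-\Psi$ is even and harmonic in $B_4$, and its $L^1$ norm is at most $C\omega_*(r)$. Evenness gives $\nabla_yH(0,z)=0$. Hence in $B_3$,
$$\nabla_y\bar u-\nabla_y\Psi=G(x)\,y,\qquad G(y,z)=A'+\int_0^1\nabla_y^2H(\tau y,z)\,d\tau.\tag{4.3}$$
The matrix $G$ is symmetric. For small $r$ it satisfies $G\ge\frac\mu2I$ and $|\nabla G|\le C$.

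*Step 3: a weak bound on $\Delta v$.* We claim that every $g\in W^{2,2n}$ supported in $B_2$ satisfies
$$\Big|\int g\,\Delta v\Big|\le C\|g\|_{W^{2,2n}}\big(DS+\sqrt{DS\beta}\big).\tag{4.4}$$
Since $\Delta v$ is odd, we may assume that $g$ is odd and has norm one. Take $\chi_1\in C_c^\infty(B_3)$ equal to one on $B_2$, and define
$$\phi=\chi_1\,G^{-1}\int_0^1(\nabla_yg)(\tau y,z)\,d\tau .$$
Then $g=\phi\cdot Gy$, because $g(0,z)=0$. The dilation $y\mapsto\tau y$ multiplies $L^{2n}$ norms by at most $\tau^{-1/2}$, which is integrable. So $\|\phi\|_{W^{1,2n}}+\|\phi\|_{L^\infty}\le C$.

By (4.3) and $\Delta v=\Delta\Phi$,
$$\int g\,\Delta v=\int(\phi\cdot\nabla_y\bar u)\,\Delta v+\int\nabla(\phi\cdot\nabla_y\Psi)\cdot\nabla\Phi .$$
By (4.1) and (4.2), the last integral is at most $C\sqrt{DS\beta}$ in absolute value.

For the first integral, note that $|\Delta v|\le\chi_{\Lambda\cup\sigma\Lambda}$. On $\Lambda\cup\sigma\Lambda$, one of $\nabla u$ and $\nabla(u\circ\sigma)$ vanishes, so $|\nabla\bar u|=\frac12|\nabla v|$ there. The first integral is therefore bounded by
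$$C\int_{(\Lambda\cup\sigma\Lambda)\cap B_3}\big(|\nabla h|+|\nabla\Phi|\big)\le CDS+C\sqrt{DS\beta}.$$
This proves (4.4).

*Step 4: duality.* Take $\chi_2\in C_c^\infty(B_2)$ equal to one on $B_1$, and set $\Phi_1=\Gamma*(\chi_2\Delta v)$. Then $v+\Phi_1$ is harmonic in $B_1$. With $f=\chi_{B_1}\operatorname{sign}\Phi_1$,
$$\int_{B_1}|\Phi_1|=\int\chi_2\,(\Gamma*f)\,\Delta v .$$
The Calderón–Zygmund estimate bounds $\chi_2(\Gamma*f)$ in $W^{2,2n}$. So (4.4) gives $\beta(1)\le C(DS+\sqrt{DS\beta})$. Young's inequality finishes the proof. ∎

The factor $D(4r)$ in Lemma 4 is summable over scales, by Proposition 3. This gives the expansion of the odd part.

**Proposition 5.** *Suppose $\varepsilon\le\omega$ with $\omega$ admissible. There is a homogeneous cubic $q$ with $|q|\le C$ such that, for small $r$,*
$$\|v-q\|_r\le C(n,\mu,\omega)\,r^3\omega(r).$$

*Proof.* Fix a small $r_0$ and put $r_i=4^{-i}r_0$. Write $D_i,S_i,\beta_i$ for the values at $r_i$. We have
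$$\sum_{i\ge l}D_i\le CE(r_l).\tag{4.5}$$
Iterating Lemma 4 gives
$$\beta_l\le4^{-5l}S_0+C\sum_{i<l}4^{-5(l-i)}D_iS_i.\tag{4.6}$$

*Step 1: polynomial approximation.* For $j\in\{2,3\}$ put $K_j(s)=\min\{4^{-js},4^{-(j+1)s}\}$. Suppose that $\sum_i4^{ji}D_iS_i<\infty$. We claim that some polynomial $P_j$ of degree at most $j$ satisfies
$$\|v-P_j\|_{r_l}\le C4^{-(j+1)l}S_0+C\sum_{i\ge0}K_j(l-i)D_iS_i\qquad(l\ge0),\tag{4.7}$$
with $C$ independent of $r_0$.

Let $h_i$ attain $\beta_i$. Set $g_0=h_0$ and $g_i=h_i-h_{i-1}$ for $i\ge1$. Then $g_i$ is harmonic in $B_{r_i}$, with $\|g_0\|_{r_0}\le2S_0$ and $\|g_i\|_{r_i}\le C(\beta_i+\beta_{i-1})$. Let $T_jg_i$ be its Taylor polynomial of degree $j$ at $0$.

By (4.6), the series $P_j=\sum_iT_jg_i$ converges. In $B_{r_l}$,
$$v-P_j=(v-h_l)+\sum_{i\le l}(g_i-T_jg_i)-\sum_{i>l}T_jg_i .$$
Interior estimates bound the $\|\cdot\|_{r_l}$ norm of the $i$-th term of either sum by $CK_j(l-i)\|g_i\|_{r_i}$. Insert (4.6), and use $K_j(s-a)\le4^{4a}K_j(s)$ for $a\ge0$ to sum the geometric series. This gives (4.7).

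*Step 2: cubic growth.* Since $p\circ\sigma=p$, we have $S_i=o(4^{-2i})$. By (4.5), Step 1 applies with $j=2$, and the right side of (4.7) is $o(4^{-2l})$. Hence $P_2=0$. Since $|v|$ is subharmonic,
$$S_{l+1}\le C4^{-3l}S_0+C\sum_iK_2(l-i)D_iS_i .$$

For $\tau>0$ let $W_i=4^{-3i}+\tau4^{-2i}$ and $M_\tau=\sup_iS_i/W_i$, which is finite. We have $K_2(l-i)W_i\le W_l\le64W_{l+1}$. Therefore
$$M_\tau\le CS_0+CM_\tau\sum_iD_i .$$
By (4.5) and $E\le C\omega_*$, we can fix $r_0=r_0(n,\mu)$ so that the last term is at most $M_\tau/2$. Letting $\tau\to0$ gives $S_i\le C4^{-3i}$.

*Step 3: the cubic term.* Now Step 1 applies with $j=3$. It gives
$$\|v-P_3\|_{r_l}\le C4^{-3l}\Big(4^{-l}+\sum_{i<l}4^{i-l}D_i+\sum_{i\ge l}D_i\Big)\le Cr_l^3\,\omega(r_l),$$
where we used (4.5), $D\le E\le C\omega$ and admissibility. Since $|v|\le C|x|^3$, the polynomial $q=P_3$ is a homogeneous cubic with $|q|\le C$. ∎

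## 5. The covering manifold

**Proposition 6.** *Let $x_*\in\Sigma_m$ with $1\le m\le n-1$, and let $x_*\in\Sigma'\subset\Sigma$. Suppose that $\omega$ is admissible and that $\varepsilon_x(r)\le\omega(r)$ for all $x\in\Sigma'$ near $x_*$ and all $r$ below a common threshold. Then, near $x_*$, the set $\Sigma'$ lies in an $m$-dimensional $C^{2,\omega}$ manifold.*

*Proof.* After rescaling, we may assume that $u$ is a solution in $B_3(x_*)$ and that the threshold is $1$. We only consider points of $\Sigma'$ in a small neighborhood of $x_*$.

Let $x_0,x_1$ be two such points, at distance $d$. On $B_{2d}(x_0)$ the polynomials $p_{x_0}(\cdot-x_0)$ and $p_{x_1}(\cdot-x_1)$ differ by at most $Cd^2\omega(d)$. Comparing their Hessians, and their gradients at $x_1$, gives
$$|A_{x_0}-A_{x_1}|\le C\omega(d),\qquad|A_{x_0}(x_1-x_0)|\le Cd\,\omega(d).\tag{5.1}$$

*Step 1: a paraboloid at each point.* Let $2\mu$ be the least positive eigenvalue of $A_{x_*}$. By (5.1), each $A_x$ has $n-m$ eigenvalues at least $\mu$, and $m$ eigenvalues in $[0,\mu/4]$. Let $L_x$ be the spectral subspace of the latter. Let $\sigma_x$ be the reflection through $x+L_x$, and let $q_x$ be the cubic given by Proposition 5.

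In coordinates $(y,z)\in L_x^\perp\times L_x$ we have $A_x=A'\oplus A''$. For polynomial maps $g:L_x\to L_x^\perp$ of degree at most two, define
$$\mathcal Ag(z)=A'g(z)-(A''z\cdot\nabla)g(z).$$
In eigencoordinates, $\mathcal A$ is diagonal on monomials, with eigenvalues at least $\mu/2$. So there is a unique homogeneous quadratic map $b_x$ with
$$\mathcal Ab_x(z)=-\tfrac12\nabla_yq_x(0,z),$$
and $|b_x|\le C$. Set $M_x=\{x+\zeta+b_x(\zeta):\zeta\in L_x\}$.

*Step 2: comparing two reflections.* Use subscripts $0,1$ for $x_0,x_1$, and abbreviate $\omega=\omega(d)$. Work in the coordinates attached to $x_0=0$, with the corresponding operator $\mathcal A$, and write $x_1=(y_1,z_1)$.

By (5.1), $|y_1|+|A''z_1|\le C\omega d$. By (5.1) and the spectral gap, $x_1+L_1$ is the graph of an affine map $\ell(z)=a+\Theta z$ with
$$\kappa:=|a|+d|\Theta|\le C\omega d .$$

The projection of $(y,z)\in B_{2d}$ onto this graph is $(\ell(z'),z')$, where $z'-z=\Theta^{\mathsf T}(y-\ell(z'))$. Hence
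$$\sigma_1x-\sigma_0x=2\big(\ell(z),\Theta^{\mathsf T}y\big)+O(\omega\kappa).$$
Since $\nabla p_0(\sigma_0x)=(-A'y,A''z)$, we get
$$p_0(\sigma_1x)-p_0(\sigma_0x)=-2\,y\cdot\mathcal A\ell(z)+O(\omega\kappa d).$$

For $w=u-p_0$, the Caccioppoli inequality gives $\|\nabla w\|_{3d}\le C\omega d$. The maps $(1-\tau)\sigma_0+\tau\sigma_1$, for $0\le\tau\le1$, are uniformly bi-Lipschitz and send $B_{2d}$ into $B_{3d}$. Integrating in $\tau$ gives
$$\|w\circ\sigma_1-w\circ\sigma_0\|_{2d}\le C\omega\kappa d .$$

On the other hand, $u\circ\sigma_1-u\circ\sigma_0=(u-u\circ\sigma_0)-(u-u\circ\sigma_1)$. Apply Proposition 5 at both points, and use the equivalence of norms on cubic polynomials. This gives
$$q_0(x)-q_1(x-x_1)+2\,y\cdot\mathcal A\ell(z)=O\big(\omega(d^3+\kappa d)\big)\quad\text{on }B_{2d}.\tag{5.2}$$

*Step 3: the paraboloids agree to second order.* The first two terms of (5.2) are $O(d^3)$, while $\sup_{B_{2d}}|y\cdot\mathcal A\ell|\ge c\kappa d$. Since $\omega$ is small, $\kappa\le Cd^2$. So the right side of (5.2) is $O(\omega d^3)$. The terms of degree three then give $|q_0-q_1|\le C\omega$.

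Replace $q_1$ by $q_0$ in (5.2), and take $\nabla_y$ at $y=0$. Using $|y_1|\le C\omega d$, we find
$$\mathcal Ab_0(z)-(\mathcal Ab_0)(z-z_1)-\mathcal A\ell(z)=O(\omega d^2)\qquad(|z|\le3d).$$
Since $|A''z_1|\le C\omega d$, the maps $(\mathcal Ab_0)(\cdot-z_1)$ and $\mathcal A[b_0(\cdot-z_1)]$ differ by $O(\omega d^2)$ on this ball. The operator $\mathcal A$ commutes with dilations and has a bounded inverse. Therefore
$$b_0(z)=\ell(z)+b_0(z-z_1)+O(\omega d^2)\qquad(|z|\le3d).\tag{5.3}$$

Let $\zeta\in L_1$ with $|\zeta|\le2d$, and write $x_1+\zeta=(\ell(z),z)$. A rotation within $C\omega$ of the identity takes $L_1$ to $L_0$. After this rotation, the linear systems defining $b_0$ and $b_1$ differ by $O(\omega)$. So $b_1(\zeta)=b_0(z-z_1)+O(\omega d^2)$, and (5.3) gives
$$x_1+\zeta+b_1(\zeta)=(b_0(z),z)+O(\omega d^2).\tag{5.4}$$

*Step 4: extension.* Let $\Pi$ be the orthogonal projection onto $L_{x_*}$. Near $x$, the paraboloid $M_x$ is the graph of a map $g_x$ over a ball of fixed radius about $\Pi x$. These maps have uniformly bounded $C^3$ norms.

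By (5.1), $d/2\le|\Pi x_0-\Pi x_1|\le d$. By (5.4), $|g_{x_0}-g_{x_1}|\le Cd^2\omega(d)$ on the ball of radius $d$ about $\Pi x_1$. Since $d\le C\omega(d)$, the same bound holds for the second-order Taylor polynomials of $g_{x_i}$ at $\Pi x_i$.

Applying (D) to each component gives a $C^{2,\omega}$ map whose graph contains all the points under consideration. ∎

**Proof of Theorem 1.** Proposition 6, with $\Sigma'=\Sigma$ and the modulus from (A), gives the $C^2$ statement. The stated moduli follow from Proposition 6, (C) and the upper bound in Theorem 2, which we prove next. For $\Sigma'=\Sigma_{n-1}$, take $\omega(r)=Cr^\alpha$. ∎

## 6. The upper bound in Theorem 2

Let $m=n-k$, and let $\mu$ now be the least positive eigenvalue of $A$. Constants in this section depend only on $n$. Put
$$t=\log(1/r),\qquad T=\log(1/F(r)).$$
By (3.2), it suffices to bound $F$.

**Lemma 7.** *For small $r$, either $\bar D\ge cF$, or in suitable orthonormal coordinates $\Psi_r\ge cF$ on the box*
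$$|x_1-1|\le c,\qquad|x_i|\le c\ \ (2\le i\le m),\qquad|x_{m+1}|\le c\sqrt{\tfrac F{F+\mu}},\qquad x_i=0\ \ (i>m+1).$$

*Proof.* Let $\nu\ge0$ be the least number with $\nabla^2(p+Q_r)+\nu I\ge0$, and put
$$p'=\frac{p+Q_r+\frac\nu2|x|^2}{1+n\nu}.$$
Then $p'\ge0$, $\Delta p'=1$ and $|p+Q_r-p'|\le C\nu$. By (B), (2.1) and (3.1),
$$|p-p'|\le C\|u_r-p'\|_{L^2(\partial B_1)}\le C\|u_r-p'\|_4\le C(\nu+\bar D).$$
Hence $F\le C(|Q_r|+\bar D)\le C(\nu+\bar D)$.

If $\bar D/F$ is small, it follows that $\nu\ge cF$. Diagonalize $\nabla^2(p+Q_r)$ with its eigenvalues in increasing order. The first equals $-\nu$. Since $|Q_r|\le CF$, the first $m$ are at most $CF$, and the next is at most $\mu+CF$. So $p+Q_r\le-cF$ on the box. The claim follows from (3.1) and $u_r\ge0$. ∎

### The case $k\ge3$

In the second alternative of Lemma 7, integrate $\Psi_r$ over the slice $x_{m+1}=0$ of the box. Let $\eta$ denote the last $k$ coordinates of $\xi$. For every $\delta>0$,
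$$cF\le\int_{\Lambda_r\cap B_8}|\eta|^{2-k}\,d\xi\le C(\delta^2+\delta^{2-k}\bar D).$$
Take $\delta=\bar D^{1/k}$. In both alternatives we obtain $rF'=\bar D\ge cF^{k/2}$. Thus $\frac d{dt}F^{1-k/2}\ge c$, and $F\le C\omega_k$.

### The case $k=2$

Work on $t\ge t_*$, where $t_*$ is a large dimensional constant. The quantity $FT$ decreases to $0$ as $t$ increases. Let $t_1\ge t_*$ be the first time at which $FT\le\mu$.

*The range $t_*\le t<t_1$.* Here the box has width at least $cT^{-1/2}$ in the variable $x_{m+1}$. For $\xi\in B_8$, the integral of $\Gamma(x-\xi)$ over the first $m$ variables of the box is at most $C\log(C/|x_{m+1}-\xi_{m+1}|)$. So the mean of $\Gamma(\cdot-\xi)$ over the box is at most $C\log T$.

In both alternatives of Lemma 7 we get $F\le C\bar D\log T$. Hence $dT/dt=\bar D/F\ge5/T$, and
$$T\ge3\sqrt t-C\qquad(t_*\le t\le t_1).\tag{6.1}$$

*The range $t\ge t_1$.* Use coordinates $x=(y,z)$ and $\xi=(\eta,\zeta)$ in $\mathbb R^2\times\mathbb R^m$, with $\ker A=\{y=0\}$. On this axis,
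$$-Q_r(0,z)=:\lambda(z)=\tfrac12z\cdot N(r)z,\qquad N(r)=\frac1{|\mathbb S^{n-1}|}\int_{\Lambda\cap B_r}\frac{n\,\zeta\otimes\zeta-|\xi|^2I}{|\xi|^{n+2}}\,d\xi.\tag{6.2}$$
On $\Lambda\cap B_r$ we have $\mu|\eta|^2\le2p(\xi)\le CF|\xi|^2$, so $|\eta|^2\le C|\xi|^2/T$. Therefore
$$|\mathbb S^{n-1}|\operatorname{tr}N\ge(2-C/T)\,E.\tag{6.3}$$

Fix a smooth $\psi\ge0$ supported in $[1,2]$, with $\int\psi(s)s^{n-1}ds=1$. Since $m|\mathbb S^{n-1}|=2\pi|\mathbb S^{m-1}|$, we have
$$4\pi\int\psi(|z|)\lambda(z)\,dz=|\mathbb S^{n-1}|\operatorname{tr}N,$$
$$4\pi\int\psi(|z|)\,\Gamma((0,z)-\xi)\,dz=\psi(|\xi|)\log|\eta|^{-2}+O(1)\qquad(\xi\in B_8).$$

Let $V(r)=\int_{\Lambda_r}\psi(|\xi|)\,d\xi$. Integrate the inequality $u_r(0,z)\ge0$ against $\psi(|z|)$, using (3.1) and (6.3). Since $\int_{\mathbb R^2}(\log|\eta|^{-2}-Y)^+d\eta=\pi e^{-Y}$, we obtain
$$2E\le YV+C\big(e^{-Y}+\bar D+E/T\big)\qquad\text{for every }Y>0.\tag{6.4}$$

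By Fubini's theorem, $g(r)=\int_0^rV(s)\,ds/s$ satisfies $E(r)\le g(r)\le E(2r)\le E(r)+C\bar D(r)$. For a constant $K\ge1$, set
$$f=g+KF/T,\qquad X=\log(1/f),\qquad Y=X+\log X .$$
Then $F/T\le f\le C_KF$, so $Y/T\to1$ uniformly as $r\to0$. Also $e^{-Y}=f/X$ and $F\le C(f+\bar D)$. If $t_*$ is large depending on $K$, then (6.4) gives
$$2f\le YV+C_0\bar D+C_Kf/Y,$$
with $C_0$ independent of $K$.

On the other hand, $rf'\ge V+K\bar D/T$, so $Yrf'\ge YV+K\bar D/2$. Fix $K\ge2C_0$. Then
$$\frac{dY}{dt}\ge\frac{dX}{dt}=\frac{rf'}f\ge\frac2Y-\frac C{Y^2}.$$
For a large constant $C_1$, this gives $\frac d{dt}(Y+C_1)^2\ge4$. By (6.1), we can also arrange that $Y+C_1\ge2\sqrt{t_1}$ at $t=t_1$. So $Y\ge2\sqrt t-C_1$ for $t\ge t_1$, and
$$E\le f\le Ye^{-Y}\le C\omega_2 .$$

For $t\le t_1$, the bound $E\le CF\le C\omega_2$ follows from (6.1). Since $D\le E$, we get $\bar D\le C\omega_2$, and hence $F\le C\omega_2$. ∎

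## 7. The lower bound in Theorem 2

Assume that $0$ is anomalous. Constants may now depend on $u$. Choose coordinates with $\ker A=\{y=0\}$. Put $\varphi(s)=s^{k/2}$ if $k\ge3$, and $\varphi(s)=s/\log(1/s)$ if $k=2$.

Since $|u_r-p|\le CF$ in $B_4$,
$$\Lambda_r\cap B_4\subset\{|y|\le C\sqrt F\}.\tag{7.1}$$
For $k\ge3$ this gives $D\le C\varphi(F)$. For $k=2$, (3.1) gives $\Psi_r\le CF$ in $B_4$. Integrating this over $\{y=0,\ |z|<2\}$ and using (7.1) gives $TD\le CF$. So $D\le C\varphi(F)$ in both cases.

We claim that, for small $r$,
$$\bar D(r)\le C\varphi(F(r)).\tag{7.2}$$
Let $\gamma=1/(2k)$, and let $s$ maximize $\rho^{-\gamma}F(\rho)$ over $\rho\in[r,1]$. By (C) and (3.2), $r^{-\gamma}F(r)\to\infty$, so $s\to0$ as $r\to0$. By the choice of $s$, for all small $\rho$,
$$\varphi(F(\rho))\le\varphi(F(s))\max\{1,(\rho/s)^{1/2}\}.$$
Also $s\le C\varphi(F(s))$, because $F(s)\ge cs^\gamma$. The definition of $\bar D$ now gives
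$$sF'(s)=\bar D(s)\le C\varphi(F(s))<\gamma F(s).$$
Thus $\rho^{-\gamma}F(\rho)$ has negative derivative at its maximum point $s$. This forces $s=r$, and (7.2) follows.

By (3.2) and (7.2), $\varepsilon\asymp F\asymp E$. If $k\ge3$, then (7.2) gives $\frac d{dt}F^{1-k/2}\le C$. Hence $F\ge c\,\omega_k$, as required.

### The case $k=2$

Here we need the shape of the contact set. By the classical formula for the interior potential of an ellipse, there is a centered ellipse $\mathcal E\subset\mathbb R^2$ of area one on which
$$U(y)=p(y)+\frac1{2\pi}\int_{\mathcal E}\log\frac{|\eta|}{|y-\eta|}\,d\eta$$
vanishes. Its semiaxes are inversely proportional to the two positive eigenvalues of $A$.

The function $y\cdot\nabla U-2U$ is harmonic outside $\mathcal E$, vanishes on $\partial\mathcal E$, and tends to $+\infty$ at infinity. It is therefore positive outside $\mathcal E$, and integration along rays shows that $U>0$ there. So $U$ is a solution with contact set $\mathcal E$.

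With $\lambda$ as in (6.2), put
$$h=F/T,\qquad\mathcal L=\log(1/h),\qquad a(z)=4\pi\lambda(z)^+/\mathcal L,\qquad\Lambda^*=\{(y,z):y\in\sqrt{a(z)}\,\mathcal E\}.$$
On bounded sets, $a$ and its Lipschitz constant are $O(h)$. By (7.2), $\bar D\le Ch$.

**Lemma 8.** *For small $r$, $\ |(\Lambda_r\triangle\Lambda^*)\cap B_1|\le Ch/T$.*

*Proof.* Let $\rho=1/T$, which is much larger than $\sqrt F$. Define
$$\theta(R)=\sup_{|z_0|\le R}\rho^{-m}\,|(\Lambda_r\triangle\Lambda^*)\cap B_\rho(0,z_0)| .$$
By (7.1), $\theta(3)\le CF=ChT$.

Fix $|z_0|\le R\le5/2$. Write $B_s'=B_s(0,z_0)$, $a_0=a(z_0)$, $\lambda_0=\lambda(z_0)$ and $Z=\sqrt{a_0}\,\mathcal E\times\mathbb R^m$. Let $W=a_0U(y/\sqrt{a_0})$ if $\lambda_0>0$, and $W=p-\lambda_0$ otherwise. Then $W$ is a solution whose contact set is $Z$, up to a null set.

If $\lambda_0>0$, then
$$\frac1{2\pi}\int_{\sqrt{a_0}\mathcal E}\log|\eta|\,d\eta=-\lambda_0+\frac{a_0}{4\pi}\log\frac{a_0}h+O(a_0)=-\lambda_0+O(h).$$
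So in either case the function $W-p+\lambda_0-\Gamma*\chi_{Z\cap B'_{1/4}}$ is harmonic in $B'_{1/4}$ and has $L^1$ norm $O(h)$. It is therefore $O(h)$ in $B'_{1/8}$.

In $B'_{8\rho}$ we have $Q_r=-\lambda_0+O(F\rho)=-\lambda_0+O(h)$. The part of $\Psi_r$ coming from outside $B'_{1/4}$ is also $O(h)$ there. By (3.1),
$$|u_r-W|\le Ch+\Gamma*\chi_{(\Lambda_r\triangle Z)\cap B'_{1/4}}\quad\text{in }B'_{8\rho}.$$

For $\rho\le s\le1/4$ we have $|(\Lambda^*\triangle Z)\cap B_s'|\le Chs^{m+1}$. Covering the tube (7.1) by balls of radius $\rho$ then gives
$$|(\Lambda_r\triangle Z)\cap B'_s|\le Cs^m\big(\theta(R+\tfrac12)+hs\big).$$
Average the bound on $|u_r-W|$ over $B'_{8\rho}$, and sum over the $O(\log T)$ dyadic values of $s$. Since $|u_r-W|$ is subharmonic,
$$\sup_{B'_{4\rho}}|u_r-W|\le C\big(h+\theta(R+\tfrac12)\log T\big).$$

Now test (2.1), for $v=u_r-W$, with
$$\phi=\chi\,\log\frac{25\rho^2}{|y|^2+F},$$
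where $\chi$ is a standard cutoff supported in $B'_{4\rho}$ and equal to one on $B'_\rho$. We have $\phi\ge0$ and $\int|\Delta\phi|\le C\rho^m$. On $(\Lambda_r\triangle Z)\cap B_\rho'$ we have $\phi\ge cT$. Adding the contribution of $\Lambda^*\triangle Z$, we obtain
$$\theta(R)\le\frac CT\big(h+\theta(R+\tfrac12)\log T\big).$$
Three applications give, in turn,
$$\theta(\tfrac52)\le Ch\log T,\qquad\theta(2)\le Ch(\log T)^2/T,\qquad\theta(\tfrac32)\le Ch/T .$$
Covering the tube inside $B_1$ by $C\rho^{-m}$ balls of radius $\rho$ proves the lemma. ∎

By (6.2), $N(r)-N(r/2)$ is an integral over $\Lambda_r\cap(B_1\setminus B_{1/2})$. Replace $\Lambda_r$ by $\Lambda^*$ using Lemma 8. Then collapse each cross-section to the axis, with error $O(h\sqrt F)$. Since $a$ is homogeneous of degree two,
$$N(r)-N(r/2)=\frac{2\log2}{\mathcal L}\,\frac m{|\mathbb S^{m-1}|}\int_{\mathbb S^{m-1}}\lambda(z)^+\,(n\,z\otimes z-I)+O(F/T^2).$$

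Let $\nu(r)$ be the largest eigenvalue of $N(r)$, with unit eigenvector $e$. By (6.2) and (6.3), $\nu\asymp F$. Apply the divergence theorem to the field $\lambda(z)^+(z\cdot e)\,e$ in the unit ball of $\mathbb R^m$. Since $n=m+2$,
$$\int_{\mathbb S^{m-1}}\lambda^+\big(n(z\cdot e)^2-1\big)=\nu\int_{\mathbb S^{m-1}\cap\{\lambda>0\}}(z\cdot e)^2\le\nu\,\frac{|\mathbb S^{m-1}|}m .$$
Consequently,
$$\nu(r/2)\ge\nu(r)\Big(1-\frac{2\log2}{\mathcal L}-\frac C{T^2}\Big).$$

Put $X=\log(1/\nu)$ and $Y=X+\log X$. Then $Y=\mathcal L+O(1)$, and the last inequality gives
$$Y(r/2)\le Y(r)+\frac{2\log2}{Y(r)}+\frac C{Y(r)^2}.$$
For a large constant $C_2$ and all small $r$, the quantity $(Y-C_2)^2$ therefore increases by at most $4\log2$ when $r$ is halved. So $Y\le2\sqrt t+C$. Finally,
$$\varepsilon\asymp\nu=Xe^{-Y}\ge\tfrac12Ye^{-Y}\ge c\,\omega_2 .$$
This completes the proof of Theorem 2. ∎
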